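\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ddb}{\partial_z\partial_{\bar z}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

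\title[Outliers of multidimensional Toeplitz matrices]{Outliers of randomly perturbed Toeplitz matrices in higher dimensions: surface law and Ginibre statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a Toeplitz matrix with a smooth symbol on a convex subset of $\Z^d$, $d\ge2$, of size $N$, and add a random matrix of small norm. We show that the eigenvalues outside the range of the symbol obey a law of large numbers at the order $N^{d-1}$. Their limiting density is an explicit integral over the boundary. It depends neither on the law nor on the size of the noise, and it is positive exactly where the symbol has a non-zero winding vector. For Gaussian noise these eigenvalues have Ginibre local statistics near typical points. Both results contrast with dimension one, where the outliers converge to the zeros of a non-universal random analytic function.
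\vskip.5cm
\par\noindent\textsc{R\'esum\'e.}
Pour une matrice de Toeplitz en dimension $d\ge 2$ faiblement bruit\'ee, les valeurs propres situ\'ees hors de l'image du symbole v\'erifient une loi des grands nombres \`a l'ordre $N^{d-1}$, de densit\'e explicite et universelle. Si le bruit est gaussien, leurs statistiques locales pr\`es d'un point typique sont celles de Ginibre.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{int}

A very small perturbation can move the eigenvalues of a non-normal matrix over a macroscopic distance, see \cite{TrEm05}, and one would like to know where a typical perturbation sends them. Toeplitz matrices are the basic test case. They are also the Hamiltonians of non-hermitian lattice models \cite{HaNe96}, where dimensions two and higher are of particular current interest \cite{WaSoWa24}.

In dimension one, most eigenvalues of a noisy Toeplitz matrix approach the curve traced by the symbol \cite{BaPaZe20,SjVo21}. A few of them, the \emph{outliers}, stay in the regions around which this curve winds. Sj\"ostrand and Vogel \cite{SjVo15,SjVo16} computed their average density for Jordan blocks and for bi-diagonal matrices.

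In this paper we describe the outliers in every dimension $d\ge2$, for every smooth scalar symbol and every convex shape. Let $\T^d=(\R/2\pi\Z)^d$, with its normalized Haar measure, and let $p\in C^\infty(\T^d;\C)$. Let $\Omega\subset\R^d$ be non-empty, open, bounded and convex. For $N\gg1$ we put
\begin{equation}\label{int.1}
\Lambda=N\Omega\cap\Z^d,\qquad n=\#\Lambda\asymp N^d,\qquad
P=\big(\widehat p(x-y)\big)_{x,y\in\Lambda},
\end{equation}
and we consider
\begin{equation}\label{int.2}
P_\delta=P+\delta Q,\qquad N^{-C_0}\le\delta\le N^{-d/2-1/C_0}.
\end{equation}
Here $C_0$ is an arbitrarily large constant. The entries of $Q$ are independent copies of a fixed real or complex sub-Gaussian random variable with mean $0$ and variance $1$. Since $\|Q\|$ is of order $N^{d/2}$, the upper bound on $\delta$ only says that the perturbation is polynomially small in norm.

Let $\cU=\C\setminus p(\T^d)$. For $z\in\cU$ we can write
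\begin{equation}\label{int.3}
p(\theta)-z=\e^{iw\cdot\theta}\e^{g_z(\theta)},\qquad w=w(z)\in\Z^d,\quad g_z\in C^\infty(\T^d).
\end{equation}
The \emph{winding vector} $w$ is locally constant, and locally $g_z$ can be chosen holomorphic in $z$.

A unit vector $\nu\in\R^d$ defines a total order on $\Z^d$: we write $k\succ0$ if the first non-zero term of the sequence $k\cdot\nu,k_1,\dots,k_d$ is positive. Let
\begin{equation}\label{int.4}
f_{z,\nu}(\theta)=\exp\Big(-\sum_{k\succ0}\widehat g_z(\pm k)\e^{ik\cdot\theta}\Big),
\end{equation}
with the sign $+$ if $w\cdot\nu<0$ and the sign $-$ otherwise. We define
\begin{equation}\label{int.5}
\begin{split}
&\kappa(z,\nu,s)=\inf\Big\|\Big(1+\sum_{k\succ0,\ k\cdot\nu\le s}c_k\e^{ik\cdot\theta}\Big)f_{z,\nu}\Big\|_{L^2(\T^d)}^2,\\
&\ln K(z,\nu)=\int_0^{|w\cdot\nu|}\ln\kappa(z,\nu,s)\,ds,
\end{split}
\end{equation}
where the infimum is over finitely supported sequences $(c_k)$. Let $\nu(y)$ be the interior unit normal of $\Omega$, which exists for almost every $y\in\partial\Omega$. We denote the surface measure by $dS$ and the Lebesgue measure on $\C$ by $L(dz)$. Eigenvalues are counted with multiplicity.

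\begin{theo}\label{thm1}
Let $d\ge2$ and let $P_\delta$ be as in \eqref{int.2}. For every continuous function $\varphi$ with compact support in $\cU$,
\begin{equation}\label{eq1}
\lim_{N\to\infty}\Ex\,\bigg|\frac1{N^{d-1}}\sum_{\lambda\in\sigma(P_\delta)}\varphi(\lambda)-\int\varphi(z)\xi(z)L(dz)\bigg|=0,
\end{equation}
where
\begin{equation}\label{eq2}
\xi=\frac1\pi\ddb\Psi,\qquad \Psi(z)=\int_{\partial\Omega}\ln K(z,\nu(y))\,dS(y).
\end{equation}
The function $\Psi$ is smooth on $\cU$. The density $\xi$ vanishes where $w=0$, and
\begin{equation}\label{eq3}
\xi(z)\ge\frac1{\pi\|p-z\|_\infty^2}\int_{\partial\Omega}|w(z)\cdot\nu(y)|\,dS(y).
\end{equation}
In particular $\xi>0$ where $w\ne0$.
\end{theo}

Our second result concerns the scale $N^{-(d-1)/2}$ of the distance between neighbouring outliers. The \emph{Ginibre process} is the determinantal point process on $\C$ with kernel $\pi^{-1}\exp(\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2)$. It is the limit in distribution of the spectrum of a large matrix with independent $\mathcal N_\C(0,1)$ entries, see \cite{HoKrPeVi09}.

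\begin{theo}\label{thm2}
Assume in addition that the entries of $Q$ have the law $\mathcal N_\C(0,1)$. Let $\mathcal K$ be a compact subset of $\{z\in\cU;\,w(z)\ne0\}$. There exist $c>0$ and deterministic sets $Z_N$ with $L(Z_N)=\mO(N^{-c})$ such that, for every sequence $z_N\in\mathcal K\setminus Z_N$, the point process
\begin{equation}\label{eq4}
\Big\{\sqrt{\pi N^{d-1}\xi(z_N)}\,(\lambda-z_N);\ \lambda\in\sigma(P_\delta)\Big\}
\end{equation}
converges in distribution to the Ginibre process.
\end{theo}

Several comments are in order. First, a single realization of $P_\delta$ has eigenvalues that become dense in every component of $\cU$ with non-zero winding vector. Their density is insensitive to the noise, but it does depend on the shape $\Omega$.

Secondly, \eqref{eq2} extends the formula of \cite{SjVo16}. Let $d=1$ and $p=a_+\e^{i\theta}+a_-\e^{-i\theta}$ with $|a_+|>|a_-|$. For $z$ inside the ellipse $p(\T)$ we have
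\[
p-z=a_+\e^{i\theta}(1-\zeta_+\e^{-i\theta})(1-\zeta_-\e^{-i\theta}),\qquad|\zeta_\pm|<1.
\]
The boundary consists of two points, and \eqref{eq2} becomes
\[
\xi_1(z)=\frac2\pi\ddb\ln\sum_{k\ge0}\Big|\frac{\zeta_-^{k+1}-\zeta_+^{k+1}}{\zeta_--\zeta_+}\Big|^2,
\]
which is the average density found there. Now take $\Omega=(0,1)^d$ and $p=a_+\e^{i\theta_1}+a_-\e^{-i\theta_1}+q(\theta')$, $\theta'\in\T^{d-1}$. If $z-q(\T^{d-1})$ lies inside the ellipse, the prediction theorem of Helson and Lowdenslager \cite{HeLo58} evaluates \eqref{int.5} and gives
\[
\xi(z)=\int_{\T^{d-1}}\xi_1(z-q(\theta'))\,d\theta'.
\]

Thirdly, Theorem \ref{thm2} is proved only for Gaussian noise, and we do not know whether the sets $Z_N$ can be removed. Neither theorem says anything about eigenvalues in $p(\T^d)$.

The earlier results on outliers of Toeplitz matrices that we know of are one-dimensional. Davies and Hager \cite{DaHa09} bounded their number for a Jordan block. After \cite{SjVo15,SjVo16}, Basak and Zeitouni \cite{BaZe20} treated all band matrices with $\delta=N^{-\gamma}$, $\gamma>1/2$, under an anti-concentration assumption on the entries. They proved that the outliers converge to the zeros of a random analytic function whose law depends on that of the noise. Bordenave, Capitaine and Chapon \cite{BoCaCh24}, extending \cite{BoCa16}, included noise of macroscopic norm. In all these cases the number of outliers in a compact set stays bounded in probability.

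In higher dimensions, probabilistic Weyl laws describe the eigenvalues at the volume order, see \cite{Vo20} and the general comparison theorem in \cite{VoZe21}. Surface terms for Toeplitz determinants are classical when $w=0$ \cite{Li75}, and the relation between winding numbers and small singular values in dimension two is discussed in \cite{Si26}. Ginibre statistics are known for matrices with independent entries \cite{TaVu15,MaOs23}. For weakly perturbed one-dimensional semiclassical operators, on the other hand, the local statistics are described by Gaussian analytic functions \cite{NoVo21}.

In Section \ref{qm} we factorize the symbol along the tangent planes of $\Omega$. This gives about $N^{d-1}$ left and right quasimodes, holomorphic in $z$. Edges and lattice steps of the boundary produce further small singular values, of which we only control the number. Section \ref{co} isolates them in a block $B(z)$, and Section \ref{de} proves Theorem \ref{thm1}. For Theorem \ref{thm2} we show that the graph of $B(z)$ is almost constant on most microscopic discs. Conditioning on a part of the noise then leaves an exact Ginibre matrix plus an independent, almost linear function of $z$. This is done in Sections \ref{pr} and \ref{lo}.

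\medskip
\noindent\textbf{Notation.} We put $\mu=N^{d-1}$. Singular values $s_1\le s_2\le\dots$ are numbered increasingly. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. For matrices, $\mO(\cdot)$ and $o(\cdot)$ refer to the former and $o_\HS(\cdot)$ to the latter. The constants $c,C>0$ do not depend on $N$ and may change from line to line.

\section{Factorization of the symbol and quasimodes}\label{qm}

The following proposition contains all that we shall use about $P$.

\begin{prop}\label{prop1}
Let $D\Subset\cU$ be an open disc. For large $N$ there are integers $m\ge0$, $r\ge1$ with
\[
2m/\mu\to\int_{\partial\Omega}|w\cdot\nu|\,dS,\qquad r=\mO(\mu^{1-c}),
\]
and $n\times m$ matrices $E(z)$, $F(z)$, holomorphic in $D$, such that
\begin{enumerate}
\item $1/C\le E^*E\le C$ and $1/C\le F^*F\le C$ in $D$;
\item $(P-z)E$ and $F^t(P-z)$ are $\mO(N^{-\infty})$ in $D$;
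\item $s_{m+r+1}(P-z)\ge c$ in $D$;
\item $\Psi_N:=\mu^{-1}\ln(\det E^*E\,\det F^*F)$ converges to $\Psi$ in $C^\infty(D)$.
\end{enumerate}
\end{prop}

The ingredients are the Wiener--Hopf factorization on a half-space and a localization argument, both classical, see \cite{BoSi06}. We identify $\ell^2(\Z^d)$ with $L^2(\T^d)$ by sending $\delta_x$ to $\e^{ix\cdot\theta}$, so that $P=1_\Lambda p1_\Lambda$.

\subsection{Half-spaces}
Let $\bH=\{x\in\Z^d;\,x\cdot\nu\ge t\}$. Write $g_z=g_++g_-$, where $g_+$ is the sum of the Fourier modes $k\succ0$. All derivatives of $g_\pm$ are bounded uniformly in $\nu$ and $z\in D$. The operators $\e^{\pm g_+}$ preserve $\ell^2(\bH)$ and $\e^{\pm g_-}$ preserve $\ell^2(\Z^d\setminus\bH)$. In particular $1_\bH\e^{g_-}1_\bH$ is invertible on $\ell^2(\bH)$, with inverse $1_\bH\e^{-g_-}1_\bH$. Put
\[
S=\{x\in\bH;\ x+w\notin\bH\}.
\]
This is a slab of width $|w\cdot\nu|$ if $w\cdot\nu<0$, and it is empty otherwise. From $p-z=\e^{g_-}\e^{iw\cdot\theta}\e^{g_+}$ we get
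\begin{equation}\label{qm.1}
\|1_\bH(p-z)v\|\asymp\|1_{\bH\setminus S}\,\e^{g_+}v\|,\qquad v\in\ell^2(\bH).
\end{equation}
Thus $1_\bH(p-z)$ annihilates the vectors $\e^{-g_+}\delta_x=f_{z,\nu}\delta_x$, $x\in S$.

\subsection{The boundary of $\Lambda$}
We show that $\Lambda$ coincides exactly with a half-space near most points of $\Gamma=\partial(N\Omega)$. Let
\[
b=\lfloor N^{1/(20(d+1))}\rfloor,\qquad \ell=b^4.
\]
We write $|\cdot|$ for $(d-1)$-dimensional area.

Call $y\in\Gamma$ \emph{regular} if some ball of radius $\sqrt N$ contained in $N\Omega$ touches $\Gamma$ at $y$. The other points have area $\mO(\mu N^{-1/2})$, by an argument from \cite{ScWe90}. Indeed, the centres of such balls form a convex set which contains a translate of $(N-C\sqrt N)\Omega$. The nearest point projection onto this set is a contraction, and it maps the regular points onto its boundary.

Partition $\R^d$ into half-open cubes $\cB$ of side $\ell^2$, called blocks. Subdivide these into cubes $\cC$ of side $\ell$, called cells. Let $\mathcal W$ be the union of the boundaries of the cells. By averaging over translations of the grid, we may assume that the part of $\Gamma$ within distance $5b$ of $\mathcal W$ has area $\mO(\mu b/\ell)$.

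Let $\Gamma_\cB$ be the set of regular points in $\cB$. If $|\Gamma_\cB|>0$, we pick a point $y_\cB\in\Gamma_\cB$, with interior normal $\nu_\cB$. The choice will be made at the end, and until then all estimates are uniform with respect to it. Within distance $C\ell^2$ of $y_\cB$, the surface $\Gamma$ is the graph over the tangent plane of a convex function with gradient $o(1)$ and values in $[0,\varepsilon]$, where $\varepsilon=C\ell^4N^{-1/2}$.

Consider the lattice points $x\in\cB$ with $0\le(x-y_\cB)\cdot\nu_\cB\le\varepsilon$. Any $d+1$ of them span a simplex of volume $\mO(\varepsilon\ell^{2(d-1)})=o(1)$, hence of volume $0$. So they all lie in one affine hyperplane $\Pi$. We call a cell $\cC\subset\cB$ \emph{flat} if it does not meet the boundary in $\Pi$ of the convex set $N\Omega\cap\Pi$. Cells in blocks with $|\Gamma_\cB|=0$ are not flat, by definition.

In a flat cell, either all of the lattice points just considered belong to $\Lambda$ or none does. Hence
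\begin{equation}\label{qm.2}
\Lambda\cap\cC=\bH_\cC\cap\cC,\qquad \bH_\cC=\{x\in\Z^d;\ x\cdot\nu_\cB\ge t_\cC\},
\end{equation}
with $|t_\cC-y_\cB\cdot\nu_\cB|\le2\varepsilon$. By convexity, a block with $|\Gamma_\cB|>0$ contains $\mO(\ell^{d-2})$ non-flat cells, and $|\Gamma\cap\cC|=\mO(\ell^{d-1})$ for every cell. There are $\mO(\mu\ell^{-2(d-1)})$ blocks meeting $\Gamma$. Therefore the set $\Gamma'$ of points of $\Gamma$ which lie in a non-flat cell, or within distance $5b$ of $\mathcal W$, has area $\mO(\mu b^{-3})$.

Let $X$ be the set of lattice points within distance $b$ of $\Gamma$ which lie in a non-flat cell or within distance $3b$ of $\mathcal W$. The ball of radius $2b$ around such a point meets $\Gamma$ in a subset of $\Gamma'$ of area at least $cb^{d-1}$. Each point of $\Gamma'$ lies in $\mO(b^d)$ of these balls, so
\begin{equation}\label{qm.3}
\#X=\mO(\mu b^{-2}).
\end{equation}

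\subsection{Small singular values}
For a flat cell, let $S_\cC$ and $g_\pm$ be associated with $\bH_\cC$ as above. Let $S'_\cC$ be the set of points of $S_\cC\cap\cC$ at distance more than $2b$ from $\mathcal W$. The other points of $S_\cC\cap\cC$ belong to $X$. Let $E(z)$ be the matrix with the columns
\[
1_\cC\,\e^{-g_+}\delta_x\in\ell^2(\Lambda),\qquad x\in S'_\cC,\quad\cC\text{ flat},
\]
and let $m_+$ be their number. The Fourier coefficients of $p$ and $\e^{-g_+}$ decay rapidly, so \eqref{qm.1} and \eqref{qm.2} give $(P-z)E=\mO(N^{-\infty})$. Up to $\mO(N^{-\infty})$, the matrix $E^*E$ is the direct sum of the Toeplitz matrices on the sets $S'_\cC$ with the symbols $|f_{z,\nu_\cB}|^2\asymp1$. Hence $1/C\le E^*E\le C$.

Next, put $\vartheta(x)=\frac\pi2\min(1,(\dist(x,\mathcal W)/b-1)_+)$ on the flat cells and $\vartheta=0$ elsewhere. Let $\chi_0=\cos\vartheta$ and $\chi_\cC=1_\cC\sin\vartheta$. The vector $(\chi_j(x))_j$ formed by all these functions has length $1$, and it is $\mO(1/b)$-Lipschitz in $x$. By Minkowski's inequality,
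\begin{equation}\label{qm.4}
\Big(\sum_j\|[P,\chi_j]u\|^2\Big)^{1/2}\le\frac Cb\sum_k|k||\widehat p(k)|\,\|u\|=o(1)\|u\|.
\end{equation}
Suppose that $u\in\ell^2(\Lambda)$ vanishes on $X$, and that $\e^{g_+}\chi_\cC u$ vanishes on $S_\cC\cap\cC$ for each flat cell. These are at most $m_++2\#X$ linear conditions.

The function $\chi_0u$ is supported at distance more than $b$ from $\Gamma$. Since $|p-z|\ge c$, we get $\|(P-z)\chi_0u\|\ge c\|\chi_0u\|$. The function $v=\chi_\cC u$ is supported in $\bH_\cC\cap\cC$, at distance at least $b$ from $\mathcal W$. Thus $(p-z)v$ and $\e^{g_+}v$ have norm $o(\|v\|)$ outside $\cC$, and \eqref{qm.1}, \eqref{qm.2} yield
\[
\|(P-z)v\|\ge c\|\e^{g_+}v\|-o(1)\|v\|\ge c\|v\|.
\]
Summing the squares and using \eqref{qm.4}, we find $\|(P-z)u\|\ge c\|u\|$. So $P-z$ has at most $m_++2\#X$ singular values below $c$.

We apply the same construction to $P^t$, whose symbol $p(-\theta)$ has the winding vector $-w$. This gives a matrix $F(z)$ with $m_-$ columns, coming from the blocks with $w\cdot\nu_\cB>0$, and accounts for the second sign in \eqref{int.4}. Since $P-z$ and $P^t-z$ have the same singular values, $|m_+-m_-|\le2\#X$. We put $m=\min(m_+,m_-)$ and $r=2\#X+1$, and we discard the surplus columns. This proves (1)--(3). Discarding the columns changes $\mu\Psi_N$ by $\mO(r)$, so we may ignore it in the proof of (4).

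\subsection{The Gram determinants}
Fix $z$ and $\nu$, and put $\omega=|f_{z,\nu}|^2$. For $J\subset\{k\succ0\}$ let
\[
\kappa(J)=\inf\int\Big|1+\sum_{k\in J}c_k\e^{ik\cdot\theta}\Big|^2\omega\,d\theta\asymp1.
\]
Then $1/\kappa(J)$ is the $(0,0)$ entry of the inverse of the Toeplitz operator with symbol $\omega$ on $J\cup\{0\}$. Approximate $\omega$ uniformly by a trigonometric polynomial, and the function $1/t$ by a polynomial. This shows that replacing $J$ by $J\cap\{|k|\le R\}$ changes $\ln\kappa(J)$ by at most $\varepsilon_R$, where $\varepsilon_R\to0$ as $R\to\infty$, uniformly in $J$, $z$ and $\nu$.

Apply the Gram--Schmidt procedure in the order $\succ$, and use complex conjugation to change $k$ into $-k$. The logarithm of the Toeplitz determinant on $S'_\cC$ is then equal to
\[
\sum_{x\in S'_\cC}\ln\kappa(\{k\succ0;\ x-k\in S'_\cC\}).
\]
Let $\nu=\nu_\cB$ and $s(x)=x\cdot\nu-t_\cC\in[0,|w\cdot\nu|)$. If $x\notin X$, the corresponding term differs by at most $\varepsilon_R$ from $\psi_R(s(x))$, where
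\[
\psi_R(s)=\ln\kappa(\{k\succ0;\ k\cdot\nu\le s,\ |k|\le R\}).
\]
On $[0,|w\cdot\nu|)$, the function $\psi_R$ is a linear combination with bounded coefficients of the functions $1_{\{s<k\cdot\nu\}}$, where $0<k\cdot\nu\le|w\cdot\nu|$ and either $|k|\le R$ or $k=-w$. For such $k$ we claim that
\begin{equation}\label{qm.5}
\#\{x\in\cC\cap\Z^d;\ 0\le s(x)<k\cdot\nu\}=(k\cdot\nu)|\Gamma\cap\cC|+\text{error},
\end{equation}
where the absolute values of the errors add up to $o(\mu)$ over the flat cells.

Indeed, each orbit $x+\Z k$ has exactly one point with $0\le s<k\cdot\nu$. We count lattice points in a convex subset of $\R^d/\R k$ of diameter $\mO(\ell)$. It follows that the number of orbits whose line meets $\{s=0\}\cap\cC$ is
\[
(k\cdot\nu)|\{s=0\}\cap\cC|+\mO_k(\ell^{d-2}).
\]
This number differs from the left hand side of \eqref{qm.5} only through points of $X$ within distance $|k|$ of $\cC$. Further, $|\{s=0\}\cap\cC|$ equals $(1+o(1))|\Gamma\cap\cC|$, up to the area of the part of $\Gamma$ within distance $1$ of $\partial\cC$. Only $\mO(\mu\ell^{1-d})$ cells contribute, and the claim follows.

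We let $N\to\infty$ and then $R\to\infty$, and treat $F$ in the same way. Uniformly in $z\in D$, we obtain
\begin{equation}\label{qm.6}
\begin{split}
\mu\Psi_N(z)&=\sum_\cB|\Gamma_\cB|\ln K(z,\nu_\cB)+o(\mu),\\
2m&=\sum_\cB|\Gamma_\cB|\,|w\cdot\nu_\cB|+o(\mu).
\end{split}
\end{equation}
Suppose that the $y_\cB$ are independent and uniformly distributed on the $\Gamma_\cB$. Then the two sums have the means $\mu\Psi(z)+o(\mu)$ and $\mu\int|w\cdot\nu|\,dS+o(\mu)$, and variances $\mO(\mu\ell^{2(d-1)})=o(\mu^2)$. We can therefore fix the $y_\cB$ so that $2m/\mu$ has the stated limit and $\Psi_N\to\Psi$ in $L^2(D)$. By (1) and the Cauchy inequalities, all derivatives of $\Psi_N$ are locally uniformly bounded. Since $\Psi$ is continuous by its definition, (4) follows, and Proposition \ref{prop1} is proved. \qed

\medskip
We can now check \eqref{eq3}. If $\Pi_E$ is the orthogonal projection onto the range of $E$, then
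\begin{equation}\label{qm.7}
\ddb\ln\det E^*E=\|(1-\Pi_E)E'(E^*E)^{-1/2}\|_\HS^2,
\end{equation}
where the prime denotes $\partial_z$. Differentiating (2) gives
\[
(P-z)(1-\Pi_E)E'=E+\mO(N^{-\infty}).
\]
So \eqref{qm.7} is at least $m\|p-z\|_\infty^{-2}-o(1)$. The same holds for $F$, and \eqref{eq3} follows from (4). It is clear from \eqref{int.5} that $\Psi=0$ where $w=0$.

\section{Choosing adapted bases}\label{co}

Both theorems are local in $z$. We fix $z_*\in\cU$ and apply Proposition \ref{prop1} on a disc centred at $z_*$. We write $D_j=D(z_*,j\varrho)$, where $\varrho>0$ is small and independent of $N$.

The projection $\pi_E(z)=E(z)(E(z_*)^*E(z))^{-1}E(z_*)^*$ and its analogue $\pi_F(z)$ are holomorphic and bounded near $z_*$. Put
\begin{equation}\label{co.1}
A(z)=(1-\pi_F(z))^t(P-z)(1-\pi_E(z))=P-z+\mO(N^{-\infty}).
\end{equation}
Then $AE=0$ and $F^tA=0$. The next lemma is a version of the Grushin reduction \cite{SjZw07}.

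\begin{lemma}\label{lem1}
For every $z_0\in D_1$ there are $n\times n$ matrices $\bE=(E_1,E_2,E_3)$ and $\bF=(F_1,F_2,F_3)$, holomorphic in $D_4$, with blocks of widths $m$, $r$ and $n-m-r$, such that
\begin{equation}\label{co.2}
\bF^tA\,\bE=\diag(0,B,A_3),
\end{equation}
and such that the following holds, uniformly in $N$ and $z_0$.
\begin{enumerate}
\item $\bE^{\pm1}$, $\bF^{\pm1}$, $A_3^{\pm1}$ and $B$ are bounded.
\item $E_1$ and $F_1$ have the same ranges as $E$ and $F$, respectively.
\item $\bE(z_0)$ and $\bF(z_0)$ are unitary. The matrices $\bE(z_0)^*\bE(z)$ and $\bF(z_0)^*\bF(z)$ are block lower triangular, with identity blocks on the diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
A singular value decomposition gives unitary matrices $\bE^0$, $\bF^0$ such that $(\bF^0)^tA(z_0)\bE^0$ is diagonal with non-negative increasing entries. We can choose them so that their first blocks span the ranges of $E(z_0)$ and $F(z_0)$. Replace the first blocks by
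\[
E_1=E((E_1^0)^*E)^{-1},\qquad F_1=F((F_1^0)^*F)^{-1}.
\]
In the resulting bases, the first block row and the first block column of $A(z)$ vanish. Let $A_{jk}$, $j,k\in\{2,3\}$, be the other blocks. If $\varrho$ is small, then $A_3=A_{33}$ has a bounded inverse, by Proposition \ref{prop1} (3). It remains to put $E_3=E_3^0$, $F_3=F_3^0$ and
\[
E_2=E_2^0-E_3A_3^{-1}A_{32},\qquad F_2^t=(F_2^0)^t-A_{23}A_3^{-1}F_3^t.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem2}
There are harmonic functions $h_N$ on $D_4$ such that
\[
\mathcal D(z):=\sum_{j>m+r}\ln s_j(P-z)^2=h_N(z)+\mu\Psi_N(z)+\mO(r).
\]
\end{lemma}

\begin{proof}
Take $z_0=z_*$ in Lemma \ref{lem1}, and let
\[
A^\circ=(\bF^t)^{-1}\diag(0,0,A_3)\bE^{-1}.
\]
The $n-m-r$ largest singular values of $A$ and of $A^\circ$ lie in $[c,C]$, and $A-A^\circ$ has rank at most $r$. By interlacing and \eqref{co.1}, $\e^{\mathcal D}$ is $\e^{\mO(r)}$ times the product of the non-zero eigenvalues of $(A^\circ)^*A^\circ$. This product is
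\[
|\det A_3|^2\,\det\big((\bE^*\bE)^{-1}\big)_{33}\,\det\big((\bF^*\bF)^{-1}\big)_{33}.
\]
Since $|\det\bE|=1$, Jacobi's identity shows that the second factor is the Gram determinant of $(E_1,E_2)$, which is $\e^{\mO(r)}\det E_1^*E_1$. The function $\ln\det E_1^*E_1-\ln\det E^*E$ is harmonic. The third factor is treated in the same way, and $\ln|\det A_3|$ is harmonic.
\end{proof}

\section{The density of the outliers}\label{de}

For $z\in D_4$ and $t\ge0$ we put
\[
H=P_\delta-z,\qquad\Phi_t=\ln\det(H^*H+t^2),\qquad \Phi^\circ=\mathcal D+m\ln(m\delta^2/\e),
\]
where the last term is $0$ if $m=0$. We shall regularize at the scale
\[
\tau=\delta\mu^{2/5}.
\]
All estimates in this section are uniform in $z$.

\begin{lemma}\label{lem3}
If the entries of $Q$ have the law $\mathcal N_\C(0,1)$, then
\[
\Ex\Phi_t=\Phi^\circ+\mO(\mu^{1-c}),\qquad0\le t\le2\tau.
\]
\end{lemma}

\begin{proof}
By unitary invariance we may take $H=\diag(s_j)+\delta Q$, where $s_j=s_j(P-z)$. Since $\Phi_t$ increases with $t$, we need a lower bound for $t=0$ and an upper bound for $t=2\tau$.

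We use the sub-mean value property and the rotation invariance of the entries. They show that $\Ex\Phi_0$ does not increase if we erase the off-diagonal entries outside the upper left $m\times m$ block, and then replace $s_1,\dots,s_m$ by $0$. For a standard Gaussian $m\times m$ matrix $G$ and a standard complex Gaussian variable $q$,
\[
\Ex\ln|\det G|^2=m\ln(m/\e)+\mO(\ln N),\qquad \Ex\ln|s+\delta q|^2\ge\max(\ln s^2,\ln\delta^2-C).
\]
Hence $\Ex\Phi_0\ge\Phi^\circ-\mO(r\ln N)$.

For the upper bound we use the well-known duality formula
\begin{equation}\label{de.1}
\Ex\,\e^{\Phi_t}=\Ex\prod_{j=1}^n(s_j^2+|t+\delta q|^2).
\end{equation}
To check it, write $\e^{\Phi_t}=\sum_{\#I=\#J}t^{2(n-\#I)}|\det H_{I,J}|^2$ and use that distinct minors of $Q$ are orthogonal. If $\#S=n-k$, the coefficient of $\prod_{j\in S}s_j^2$ on either side is $\sum_i\binom ki^2i!\,\delta^{2i}t^{2(k-i)}$.

Let $t=2\tau$ and $Y=|t+\delta q|^2+\tau^2$. Since $s_j\le\tau$ for $j\le m$, the product in \eqref{de.1} is at most $C^r\e^{\mathcal D}Y^m\e^{CnY}$. By \eqref{int.2} we can choose $\vartheta=\mu^{-c}$, with $0<c<1/10$, such that $Cn\delta^2\le\vartheta$. We have
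\[
Y^m\le\Big(\frac{m\delta^2}{\e(1-3\vartheta)}\Big)^m\e^{(1-3\vartheta)Y/\delta^2},\qquad
(1-2\vartheta)\frac Y{\delta^2}\le(1-\vartheta)|q|^2+\frac{C\mu^{4/5}}\vartheta.
\]
As $\Ex\,\e^{(1-\vartheta)|q|^2}=1/\vartheta$, Jensen's inequality gives
\[
\Ex\Phi_{2\tau}\le\Phi^\circ+\mO(r+m\vartheta+\mu^{4/5}/\vartheta).\qedhere
\]
\end{proof}

We pass to general entries by Lindeberg's method.

\begin{lemma}\label{lem4}
Under the assumptions of Theorem \ref{thm1}, we have for $t\in\{\tau,2\tau\}$
\[
\Ex\Phi_t=\Phi^\circ+\mO(\mu^{1-c}),\qquad\operatorname{Var}\Phi_t=\mO(\mu^{6/5}).
\]
\end{lemma}

\begin{proof}
We have $\e^{\Phi_t}=\det\left(\begin{smallmatrix}t&H\\-H^*&t\end{smallmatrix}\right)$. Adding $u\in\C$ to the entry $(i,j)$ of $H$ is a perturbation of rank two, which multiplies this determinant by
\begin{equation}\label{de.2}
1+2\operatorname{Re}(u\alpha)+|u|^2\beta^2.
\end{equation}
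Here
\begin{align*}
\alpha=\alpha_{ij}&=\big((H^*H+t^2)^{-1}H^*\big)_{ji},\\
\beta^2=\beta_{ij}^2&=|\alpha|^2+t^2\big((H^*H+t^2)^{-1}\big)_{jj}\big((HH^*+t^2)^{-1}\big)_{ii}.
\end{align*}
We have $|\alpha|\le\beta\le2/t$, so \eqref{de.2} is at most $(1+2|u|/t)^2$. Exchanging the two matrices, we get the same bound for its inverse. Thus the increment $\Delta$ of $\Phi_t$ satisfies $|\Delta|\le4|u|/t$. We use this when $|u|\beta>1/10$, and Taylor's formula otherwise. For all $u$ we obtain
\begin{equation}\label{de.3}
\begin{split}
\Delta&=2\operatorname{Re}(u\alpha)+|u|^2(\beta^2-|\alpha|^2)-\operatorname{Re}(u^2\alpha^2)+\mO(|u|^3\beta^2/t),\\
\Delta&=\mO\big(|u|\beta(1+|u|/t)\big).
\end{split}
\end{equation}

Let the law of the entries be the mixture of the given law and of $\mathcal N_\C(0,1)$ with weights $s$ and $1-s$. Put $T=\tr(H^*H+t^2)^{-1}\le n/t^2$. With probability at least $1-\e^{-n}$ we have $\|Q\|\le C\sqrt n$. On this event Proposition \ref{prop1} (3) gives $T\le(m+r)t^{-2}+Cn\le C\mu t^{-2}$. Since $\sum|\alpha_{ij}|^2\le T$ and $\sum\beta_{ij}^2\le T+t^2T^2$, we get
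\begin{equation}\label{de.4}
\sum\Ex|\alpha_{ij}|^2\le C\mu t^{-2},\qquad\sum\Ex\beta_{ij}^2\le C\mu^2t^{-2}.
\end{equation}

Let a superscript $0$ indicate that the entry $q_{ij}$ has been replaced by $0$, and let $u=\delta q_{ij}$. By \eqref{de.2},
\[
\beta^2\e^{\Phi_t}=(\beta^0)^2\e^{\Phi_t^0},\qquad\alpha\,\e^{\Phi_t}=(\alpha^0+\bar u(\beta^0)^2)\e^{\Phi_t^0}.
\]
The event $|q_{ij}|\le2$ has probability at least $3/4$ and is independent of $(\alpha^0,\beta^0)$. On it we have $\Phi_t-\Phi_t^0=\mO(1)$. Hence
\[
\Ex(\beta^0)^2\le C\,\Ex\beta^2,\qquad\Ex|\alpha^0|^2\le C\,\Ex|\alpha|^2+C(\delta/t)^2\,\Ex\beta^2.
\]
The derivative $\partial_s\Ex\Phi_t$ is the sum over $(i,j)$ of the difference between the expectations for the two laws of $q_{ij}$. These laws have the same mean and the same variance. So \eqref{de.3} and \eqref{de.4} give
\[
|\partial_s\Ex\Phi_t|\le C\sum_{i,j}\Big(\delta^2\Ex|\alpha^0_{ij}|^2+\frac{\delta^3}t\Ex(\beta^0_{ij})^2\Big)=\mO(\mu^{4/5}).
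\]
The first assertion now follows from Lemma \ref{lem3}. By the Efron--Stein inequality and the second line of \eqref{de.3},
\[
\operatorname{Var}\Phi_t\le C\delta^2\sum\Ex(\beta_{ij}^0)^2=\mO(\mu^{6/5}).\qedhere
\]
\end{proof}

To remove the regularization we use a theorem of Tao and Vu \cite[Theorem 2.1]{TaVu08}. Let $Q$ have i.i.d.\ entries with a fixed law of finite non-zero variance, and let $C_1,C_2>0$. Then there is $C_3$ such that every deterministic matrix $M$ with $\|M\|\le n^{C_1}$ satisfies
\[
\Pb\big(s_1(M+Q)\le n^{-C_3}\big)=\mO(n^{-C_2}).
\]
We take $M=(P-z)/\delta$. It follows that $s_1(H)\ge N^{-C}$ outside an event of probability $\mO(n^{-4})$. For $s\ge N^{-C}$ we have
\[
\ln\frac{s^2+\tau^2}{s^2}\le C(\ln N)\ln\frac{s^2+4\tau^2}{s^2+\tau^2}.
\]
Outside the exceptional event we thus have
\[
0\le\Phi_\tau-\Phi_0\le C(\ln N)(\Phi_{2\tau}-\Phi_\tau),
\]
and the right hand side has expectation $\mO(\mu^{1-c}\ln N)$ by Lemma \ref{lem4}. Moreover $\Phi_0=\sum_\lambda\ln|z-\lambda|^2$, so that
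\[
\Ex\int_{D_4}(\Phi_\tau-\Phi_0)^2L(dz)=\mO(n^2\ln^2N).
\]
By the Cauchy--Schwarz inequality, the exceptional events contribute $o(1)$ to $\Ex\int_{D_4}(\Phi_\tau-\Phi_0)L(dz)$. Using Lemma \ref{lem4} once more, we conclude that
\begin{equation}\label{de.5}
\Ex\int_{D_4}|\Phi_0-\Phi^\circ|\,L(dz)=\mO(\mu^{1-c}).
\end{equation}

For $\varphi\in C_0^\infty(D_4)$ we have
\[
\sum_{\lambda\in\sigma(P_\delta)}\varphi(\lambda)=\frac1\pi\int(\ddb\varphi)\,\Phi_0\,L(dz).
\]
So \eqref{eq1} follows for such $\varphi$ from \eqref{de.5}, Lemma \ref{lem2} and Proposition \ref{prop1} (4). A partition of unity and uniform approximation extend it to all continuous $\varphi$ with compact support in $\cU$. This proves Theorem \ref{thm1}. \qed

\section{Preparations for the local statistics}\label{pr}

\subsection{A Ginibre matrix plus an almost linear function}
Zeros of determinants of matrix-valued Gaussian analytic functions of fixed size were studied by Krishnapur \cite{Kr09}. We need a result in which the size tends to infinity.

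\begin{prop}\label{prop2}
Let $G$ be an $m\times m$ matrix with independent $\mathcal N_\C(0,1)$ entries, and fix $R>0$. Let $M(\zeta)$ be a deterministic $m\times m$ matrix, holomorphic in $D(0,R)$. Assume that there are matrices $M_0$ such that, as $m\to\infty$,
\begin{equation}\label{pr.1}
\|M_0\|=\mO(1),\qquad\frac{\|M_0\|_\HS^2}m\to1,\qquad\sup_{|\zeta|<R}\|M(\zeta)-\zeta M_0\|_\HS=o(\sqrt m).
\end{equation}
Then the zeros of $\det(G+M(\zeta))$ converge in distribution to the restriction of the Ginibre process to $D(0,R)$.
\end{prop}

\begin{proof}
Put $x_j=1/(m\,s_j(G)^2)$. By the complex case of Szarek's estimate \cite[Theorem 1.2]{Sz91},
\[
\Pb\big(s_j(G)\le aj/\sqrt m\big)\le(Ca)^{2j^2},\qquad a>0.
\]
Hence the event that $x_j\le C_1j^{-2}$ for all $j$ has probability close to $1$ for large $C_1$, uniformly in $m$. We condition on singular values in this event.

For a constant matrix $M$, the singular value decomposition of $G$ gives
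\begin{equation}\label{pr.2}
f(M):=\det(1+G^{-1}M)=\sum_{I\subset\{1,\dots,m\}}\Big(\prod_{j\in I}\sqrt{mx_j}\Big)\det(UMV)_{I,I}.
\end{equation}
Here $U$ and $V$ are independent Haar unitary matrices, independent of $(x_j)$. Multiplying $U$ by diagonal unitary matrices, we see that the terms are orthogonal in $L^2(dU\,dV)$.

Suppose that $\|M\|_\HS\le\rho\sqrt m$ and $\#I=k$. The representation $\bigwedge^k\C^m$ is irreducible, so Schur orthogonality and Maclaurin's inequality give
\[
\Ex|\det(UMV)_{I,I}|^2=\binom mk^{-2}\big\|{\textstyle\bigwedge^k}M\big\|_\HS^2\le\binom mk^{-1}\rho^{2k}\le\Big(\frac{k\rho^2}m\Big)^k.
\]
The squared norm of the term $I$ in \eqref{pr.2} is therefore at most $(C_1k\rho^2)^k\prod_{j\in I}j^{-2}$. These bounds do not depend on $m$. They are summable for every $\rho$, since
\[
\sum_{\#I=k}\prod_{j\in I}j^{-2}\le\frac{\pi^{2k}}{(2k+1)!}.
\]

This has two consequences. First, the holomorphic map $M\mapsto f(M)\in L^2$ is bounded on the balls of the norm $m^{-1/2}\|\cdot\|_\HS$, uniformly in $m$. By the Cauchy inequalities it is uniformly Lipschitz there, so we may replace $M(\zeta)$ by $\zeta M_0$. Secondly, if we restrict \eqref{pr.2} to $I\subset\{1,\dots,J\}$, the error in $L^2$ tends to $0$ as $J\to\infty$, uniformly in $m$ and $|\zeta|<R$. By the mean value property, both approximations also hold locally uniformly in $\zeta$, in probability.

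Now fix $J$. The first $J$ rows of $\sqrt m\,U$ can be written as $(1+o(1))X$, and the first $J$ columns of $\sqrt m\,V$ as $Y(1+o(1))$. Here $X$ and $Y$ are independent standard Gaussian matrices, and the terms $o(1)$ are $J\times J$ matrices tending to $0$ in probability. By \eqref{pr.1}, $m^{-1}Y^*M_0^*M_0Y\to1$ in probability. Conditioning on $Y$, we find that the upper left $J\times J$ corner of $\sqrt m\,UM_0V$ converges in distribution to a standard Gaussian matrix.

Every subsequence has a further subsequence along which $(x_j)_{j\ge1}$ converges in distribution. Along it, $f(M(\cdot))$ converges in distribution, locally uniformly, to a random holomorphic function. The limit takes the value $1$ at the origin, and its law does not depend on $M$. By Hurwitz's theorem the zeros converge as well. We identify their limit by taking $M(\zeta)=-\zeta$, for which the zeros are the eigenvalues of $G$.
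\end{proof}

\subsection{The block $B$}
From now on $w(z_*)\ne0$, so that $m\asymp\mu$. We put
\[
\eta=\delta\sqrt m,\qquad\epsilon=\delta\sqrt n=\mO(N^{-c}).
\]
For a holomorphic square matrix $B(z)$ let
\begin{equation}\label{pr.3}
\begin{split}
\cX_B&=\ddb\ln\det(BB^*+\eta^2)\\
&=\eta^2\big\|(BB^*+\eta^2)^{-1/2}B'(B^*B+\eta^2)^{-1/2}\big\|_\HS^2.
\end{split}
\end{equation}
This is the area density of the curve traced in the Grassmannian by the row space of the matrix $(B(z),\eta)$. The next lemma is a small area estimate for holomorphic curves. What matters for us is that its constants do not depend on the dimension.

\begin{lemma}\label{lem5}
Let $B$ be holomorphic near $\overline{D(z_0,2\rho)}$, and assume that $\int_{D(z_0,2\rho)}\cX_B\,L(dz)\le\varepsilon$, where $\varepsilon$ is below an absolute constant. Then there is an invertible holomorphic matrix $T(z)$ on $D(z_0,\rho)$ such that
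\[
\|T(z)(B(z),\eta)-W_0\|_\HS^2\le C\varepsilon.
\]
Here $W_0$ is a constant matrix with orthonormal rows, $C$ is an absolute constant, and the left hand side vanishes at $z_0$.
\end{lemma}

\begin{proof}
We may take $z_0=0$ and $\rho=1$. Let $W=(B,\eta)$ and let $v(z)$ be the exterior product of its rows, so that $|v|^2=\det WW^*$. By the Riesz decomposition on $D(0,2)$, we have $\ln|v|^2=h-\mathcal G$, where $h$ is harmonic, $\mathcal G\ge0$ and $\int\mathcal G\le C\varepsilon$. After multiplying $v$ by a holomorphic function without zeros, we may assume that $h=0$. Then $|v|\le1$ and $\int(1-|v|^2)\le C\varepsilon$. Let $0\le\chi\in C_0^\infty(D(0,2))$ be equal to $1$ on $D(0,3/2)$. Then
\[
\int\chi|v'|^2=\int(\ddb\chi)(|v|^2-1)\le C\varepsilon.
\]
It follows that $|v'|^2\le C\varepsilon$ and $|v|\ge1/2$ on $D(0,1)$. So the angle $\phi$ between the complex lines through $v(z)$ and $v(0)$ is $\mO(\sqrt\varepsilon)$.

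Put $W_0=(W(0)W(0)^*)^{-1/2}W(0)$. Since $\cos^2\phi=|\det WW_0^*|^2/\det WW^*$, we can define $T=(WW_0^*)^{-1}$. Then $TW=W_0+Z$ with $ZW_0^*=0$, and
\[
1+\|Z\|_\HS^2\le\det(1+ZZ^*)=\cos^{-2}\phi\le1+C\varepsilon.\qedhere
\]
\end{proof}

The block $B$ in Lemma \ref{lem1} depends on the base point $z_0$. We show that Lemma \ref{lem5} applies to it for most $z_0$.

\begin{lemma}\label{lem6}
Let $\rho_N=\mu^{-1/2}\ln N$. There is a set $Z_N\subset D_1$ of measure $\mO(N^{-c})$ such that, for $z_0\in D_1\setminus Z_N$, the block $B$ associated with $z_0$ satisfies
\[
\int_{D(z_0,2\rho_N)}\cX_B\,L(dz)=\mO(N^{-c}).
\]
\end{lemma}

\begin{proof}
Let $\widetilde B=\diag(B,A_3)$, and let $B_*$, $\widetilde B_*$ be the corresponding matrices for the base point $z_*$. By Lemma \ref{lem1} (2), the changes of basis between the two normal forms are block upper triangular for the splitting $n=m+(n-m)$. Hence $\widetilde B=U\widetilde B_*V$, where $U^{\pm1}$ and $V^{\pm1}$ are holomorphic and bounded on $D_4$. It follows that
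\begin{gather*}
\widetilde B\widetilde B^*+\eta^2\ge c\,U(\widetilde B_*\widetilde B_*^*+\eta^2)U^*,\qquad
\widetilde B^*\widetilde B+\eta^2\ge c\,V^*(\widetilde B_*^*\widetilde B_*+\eta^2)V,\\
\widetilde B'=U\big(\widetilde B_*'+U^{-1}U'\widetilde B_*+\widetilde B_*V'V^{-1}\big)V.
\end{gather*}
Inserting this in \eqref{pr.3}, we get on $D_2$
\begin{equation}\label{pr.4}
\begin{split}
\cX_B\le\cX_{\widetilde B}&\le C\cX_{\widetilde B_*}+C\eta^2\tr(\widetilde B_*^*\widetilde B_*+\eta^2)^{-1}\\
&\le C\cX_{B_*}+C(r+n\eta^2).
\end{split}
\end{equation}
Here $r+n\eta^2=r+\epsilon^2m=\mO(\mu^{1-c})$.

The subharmonic function $\ln\det(B_*B_*^*+\eta^2)$ is $\mO(r\ln N)$ on $D_4$, so $\int_{D_2}\cX_{B_*}L(dz)=\mO(r\ln N)$. Therefore
\[
\int_{D_1}\int_{D(z_0,2\rho_N)}\cX_{B_*}\,L(dz)\,L(dz_0)=\mO(\rho_N^2\,r\ln N)=\mO(N^{-c}).
\]
The lemma follows from Markov's inequality and \eqref{pr.4}.
\end{proof}

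\section{The local statistics}\label{lo}

Let $Q$ be Gaussian and let $z_0=z_N\in D_1\setminus Z_N$. Fix $R>0$, and put
\[
a_N=\sqrt{\pi\mu\xi(z_0)}\asymp\sqrt m,\qquad\Delta_N=D(z_0,R/a_N).
\]

We first replace $P-z$ by the matrix $A(z)$ of \eqref{co.1}. For every deterministic $M$ we have $\Ex\|(M+\delta Q)^{-1}\|\le Cn/\delta$, as one sees by considering the distance from each row to the span of the others. We apply the inequality $\ln|\det(1+X)|\le n\|X\|$ in both directions and get
\[
\Ex\,\big|\ln|\det(P_\delta-z)|-\ln|\det(A(z)+\delta Q)|\big|=\mO(N^{-\infty}).
\]
So the smooth linear statistics of the two rescaled zero sets differ by $o(1)$ in probability. From now on we write $H(z)=A(z)+\delta Q$.

By unitary invariance we may assume that $\bE(z_0)=\bF(z_0)=1$ in Lemma \ref{lem1}. We denote the block rows of $Q$ by $Q_1,Q_2,Q_3$ and its blocks by $Q_{jk}$. All estimates below hold with probability tending to $1$.

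\subsection{Elimination of the third block}
Let $\cE=(E_1,E_2)$, $\cF=(F_1,F_2)$ and $\mathcal R=E_3A_3^{-1}F_3^t$. When $\|Q\|\le3\sqrt n$, we can define on $D_4$
\[
\cE^\delta=(1+\delta\mathcal RQ)^{-1}\cE=\cE+\mO(\epsilon),\qquad\cQ=\cF^tQ\,\cE^\delta.
\]
Since $\cE^\delta=\cE-\delta\mathcal RQ\cE^\delta$, it follows from \eqref{co.2} that
\begin{equation}\label{lo.1}
F_3^tH\cE^\delta=0,\qquad\cF^tH\cE^\delta=\diag(0,B)+\delta\cQ.
\end{equation}
The matrix $F_3^tHE_3=A_3+\mO(\epsilon)$ is invertible. So $F_3^tH$ is surjective, and the columns of $\cE^\delta$ form a basis of its kernel.

We claim that, uniformly on $D_3$,
\begin{equation}\label{lo.2}
\cQ=\cF^tQ\,\cE+\mO(\epsilon\sqrt m)=\mO(\sqrt m).
\end{equation}
Fix $z$, and let $\Pi$ be the orthogonal projection onto the range of $\cE(z)$. Put $S=(1+\delta Q(1-\Pi)\mathcal R)^{-1}$. Then
\[
\cQ=\cF^t(1+\delta Q\mathcal R)^{-1}Q\Pi\,\cE=\cF^tSQ\Pi\,(1+\delta\mathcal RSQ\Pi)^{-1}\cE.
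\]
The matrix $\cF^t(S-1)$ is $\mO(\epsilon)$ and is independent of $Q\Pi$. Both it and $\Pi$ have rank at most $m+r$. By the usual bound on the norm of a Gaussian matrix, we have
\[
\cF^t(S-1)Q\Pi=\mO(\epsilon\sqrt m),\qquad\cF^tQ\Pi=\mO(\sqrt m),
\]
outside an event of probability $\mO(\e^{-cm})$. This gives \eqref{lo.2} at the point $z$. All terms in \eqref{lo.2} are $\mO(\sqrt n)$-Lipschitz in $z$, so a union bound over a net of polynomial size proves the claim. By the Cauchy inequalities, \eqref{lo.2} can be differentiated on $D_2$. We write $\cQ_1$ for the first $m$ rows of $\cQ$, and $\cQ_2$ for the last $r$ rows.

\subsection{Elimination of the second block}
By Lemmas \ref{lem5} and \ref{lem6}, there is an invertible holomorphic matrix $T(z)$ such that, uniformly on $\Delta_N$,
\[
TB=W_1+o_\HS(1),\qquad\eta T=W_2+o_\HS(1),\qquad W_1W_1^*+W_2W_2^*=1,
\]
with constant matrices $W_1$, $W_2$. Consider the $r\times(m+r)$ matrix
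\[
Y(z)=TF_2^tH\cE^\delta=(0,TB)+\eta T\,\cQ_2/\sqrt m.
\]
By \eqref{lo.2}, $\|\cQ_2(z)-\cQ_2(z_0)\|_\HS=\mO(\sqrt r)$ on $\Delta_N$. Hence
\[
Y(z)=Y(z_0)+o_\HS(1).
\]
Since $r=o(m)$, we have $Q_{21}Q_{21}^*/m=1+o(1)$ and $Q_{22}/\sqrt m=o(1)$. Using \eqref{lo.2} again, we find
\[
Y(z_0)=(W_2Q_{21}/\sqrt m,\ W_1)+o(1),\qquad Y(z_0)Y(z_0)^*=1+o(1).
\]
So $Y(z)$ is surjective on $\Delta_N$. Writing its kernel as a graph over the kernel of $Y(z_0)$, we obtain a holomorphic basis
\begin{equation}\label{lo.3}
k(z)=k_0+o_\HS(1),
\end{equation}
where $k_0=k(z_0)$ is an $(m+r)\times m$ isometry.

By Lemma \ref{lem1} (3), the columns of $F_2(z)$ and $F_3$ span the space of the last $n-m$ coordinates. Thus the last $n-m$ rows of $H(z)$ are linearly independent, and the columns of $\cE^\delta k$ form a basis of their kernel $\mathcal V(z)$. This space depends only on $Q_2$ and $Q_3$. Choose an $n\times m$ isometry $V_0$ onto $\mathcal V(z_0)$, as a measurable function of $(Q_2,Q_3)$, and put
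\[
\gamma(z)=V_0^*\cE^\delta(z)k(z).
\]
The matrix $\gamma_0=\gamma(z_0)$ is unitary up to $\mO(\epsilon)$, and $V_0=\cE(z_0)k_0\gamma_0^{-1}+\mO(\epsilon)$. We claim that, on $\Delta_N$,
\begin{equation}\label{lo.4}
\gamma(z)=\gamma_0+o_\HS(1).
\end{equation}
Indeed, the increments of $\cE$ and of $\cE^\delta-\cE$ between $z_0$ and $z$ have Hilbert--Schmidt norms $\mO(1)$ and $\mO(\epsilon)$, respectively. In view of \eqref{lo.3}, it remains to estimate $\cE(z_0)^*(\cE(z)-\cE(z_0))$. By Lemma \ref{lem1} (3) only the block $(2,1)$ of this matrix is non-zero. So its rank is at most $r$, and its Hilbert--Schmidt norm is $\mO(\sqrt{r/m})$. This proves \eqref{lo.4}.

\subsection{The remaining determinant}
Let $V(z)=\cE^\delta k\gamma^{-1}$. This is the unique basis of $\mathcal V(z)$ with $V_0^*V(z)=1$, so it depends only on $(Q_2,Q_3)$. The first block row of $\bF^tH$ is $\delta F_1^tQ$. Hence $\det H$ has the same zeros in $\Delta_N$, with the same multiplicities, as the determinant of
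\begin{equation}\label{lo.5}
F_1^tQV=\cQ_1k\gamma^{-1}=G+M(z),
\end{equation}
where
\[
G=Q_1V_0,\qquad M(z)=Q_1(V(z)-V_0)+(F_1(z)-F_1(z_0))^tQV(z).
\]
The columns of $V(z)-V_0$ are orthogonal to those of $V_0$, and $(F_1(z)-F_1(z_0))^tQ$ involves only $Q_2$ and $Q_3$. So $M$ is a function of $Q_2$, $Q_3$ and $Q_1(1-V_0V_0^*)$. Consequently $G$ has independent $\mathcal N_\C(0,1)$ entries and is independent of the function $M$.

From \eqref{lo.2}--\eqref{lo.5} and Taylor's formula we get, uniformly on $\Delta_N$,
\begin{equation}\label{lo.6}
M(z)=(z-z_0)M_1+o_\HS(\sqrt m),\qquad M_1=\cQ_1'(z_0)k_0\gamma_0^{-1}=\mO(\sqrt m).
\end{equation}
The range of $k_0$ has codimension $r$. So \eqref{lo.2} also gives
\[
\|M_1\|_\HS^2=\|(F_1')^tQE_1+F_1^tQE_1'\|_\HS^2+\mO(rm+\epsilon m^2),
\]
where all matrices are evaluated at $z_0$. At this point $E_1$ and $F_1$ are isometries, and $E_1^*E_1'=F_1^*F_1'=0$. The two Gaussian matrices on the right are therefore independent. By \eqref{qm.7} and Proposition \ref{prop1} (4), the expectation of the squared norm of their sum is
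\[
m\big(\|E_1'\|_\HS^2+\|F_1'\|_\HS^2\big)=m\mu\,\ddb\Psi_N(z_0)=m\,a_N^2(1+o(1)).
\]
This norm is an $\mO(1)$-Lipschitz function of the Gaussian vector $Q$, so its fluctuations are of order $1$. We conclude that
\begin{equation}\label{lo.7}
\|M_1\|_\HS^2=m\,a_N^2(1+o(1)).
\end{equation}

By \eqref{lo.6} and \eqref{lo.7}, the function $\zeta\mapsto M(z_0+\zeta/a_N)$ satisfies \eqref{pr.1} with $M_0=M_1/a_N$. This holds with deterministic error bounds and with probability tending to $1$. The existence of such a matrix $M_0$ is a property of $M$ alone. We may therefore condition on $M$ and apply Proposition \ref{prop2}. It shows that the process \eqref{eq4} converges to the Ginibre process in $D(0,R)$.

Finally, $R$ is arbitrary, and $\mathcal K$ is covered by finitely many of the discs $D_1$. This completes the proof of Theorem \ref{thm2}. \qed

\end{document}
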